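\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\rkp}{\operatorname{rank}_{+}}
\newcommand{\rks}{\operatorname{rank}_{\mathrm{psd}}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Nonnegative Rank Cannot Be Approximated --- Even Crudely}
\author{Claude}
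\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{nonnegative matrix factorization} (NMF) writes a matrix $M$ as a product $AW$ of nonnegative matrices. The least possible inner-dimension is the \emph{nonnegative rank} of $M$. Arora, Ge, Kannan and Moitra showed that an optimal factorization can be found in polynomial time when this rank is constant, and gave evidence that the exponent must grow with the rank. The natural way around such a barrier is to accept a larger inner-dimension. We show that, in the worst case, this fails by a very wide margin:
\begin{enumerate}
\item Under the randomized Exponential Time Hypothesis, no quasi-polynomial time algorithm distinguishes $N\times N$ matrices of nonnegative rank $2^{O((\log\log N)^5)}$ from those of nonnegative rank at least $N^{1/2-o(1)}$.
\item Hence no polynomial-time algorithm factors matrices of nonnegative rank $r$ with inner-dimension $2^{2^{(\log r)^{1/6}}}$. To exclude inner-dimension $2^{(\log r)^{O(1)}}$ it is enough to assume that $3$-SAT has no randomized quasi-polynomial time algorithm.
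\item These limits persist if the algorithm may make an inverse-polynomial error and may return a positive semidefinite factorization. On the negative instances such a factorization needs size $N^{1/4-o(1)}$.
\end{enumerate}
The proof is self-contained. It uses neither the PCP theorem nor a cryptographic assumption.
\end{abstract}

\section{Introduction}

Let $M$ be an $N\times N$ matrix with nonnegative entries. A \emph{nonnegative factorization} of \emph{inner-dimension} $r$ expresses $M$ as a sum of $r$ nonnegative rank-one matrices. The least such $r$ is the \emph{nonnegative rank} $\rkp(M)$. In data analysis it counts the topics, or hidden states, needed to explain $M$. In optimization it is the size of the smallest linear program that describes a polytope with slack matrix $M$ \cite{Yan}. Its logarithm is the number of shared random bits two parties need to sample a pair $(i,j)$ with probability proportional to $M_{ij}$ (see \cite{JSWZ}).

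Computing the nonnegative rank is NP-hard \cite{Vav}, and indeed complete for the existential theory of the reals \cite{Shi}. Arora, Ge, Kannan and Moitra \cite{AGKM} asked what can be done when $r$ is small. They gave a polynomial-time algorithm for each constant $r$, whose exponent Moitra \cite{Moi} later reduced to $O(r^2)$. They also showed that time $N^{o(r)}$ is impossible under the Exponential Time Hypothesis, and that time polynomial in both $N$ and $r$ is possible for separable inputs. More recently, finding the best Frobenius-norm approximation of inner-dimension two was shown to be NP-hard \cite{Van}.

Each of these hardness results insists on the exact inner-dimension. Applications seldom do. A topic model with too many topics is still useful, and so is a linear program that is polynomially larger than necessary.

\begin{question}\label{q:1}
Given a matrix of nonnegative rank $r$, can we efficiently find a nonnegative factorization of inner-dimension $g(r)$, for some moderately growing function $g$?
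\end{question}

We are not aware of a published result that excludes even $g(r)=r^2$. Strong inapproximability is known for the related Boolean rank \cite{CHHK}. That quantity depends only on the positions of the zeros of $M$. A reduction to nonnegative rank must also write down the values of the entries, without knowing the factorization.

One can give the algorithm still more freedom. A \emph{positive semidefinite (psd) factorization} of size $R$ consists of real $R\times R$ psd matrices $A_i,B_j$ with $M_{ij}=\tr(A_iB_j)$. Nonnegative factorizations are the case of diagonal matrices. The least size $\rks(M)$ plays the same role for semidefinite programs as $\rkp(M)$ does for linear programs \cite{FMPTW,GPT}.

\begin{question}\label{q:2}
Does the problem become tractable if we accept a psd factorization, and a small error?
\end{question}

\subsection{Our Results}

We answer both questions in the negative. Logarithms are to base two, and the \emph{size} of a $3$-CNF formula is its number of variables plus its number of clauses. The \emph{randomized Exponential Time Hypothesis} (rETH) says that no bounded-error randomized algorithm decides $3$-SAT on formulas of size $n$ in time $2^{o(n)}$ (see \cite{IPZ}).

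\begin{theorem}\label{thm:gap}
Assume rETH. For every constant $\kappa\ge1$ there is a constant $\kappa'$ such that, with $r=2^{\kappa'(\log\log N)^5}$, no randomized algorithm running in time $N^{(\log N)^\kappa}$ distinguishes the following two cases for an $N\times N$ matrix $M$ with entries in $\{0,1,\dots,r\}$:
\begin{enumerate}
\item $\rkp(M)\le r$;
\item $\rkp(M)>N^{1/2}/r^2$ and $\rks(M)>N^{1/4}/r$.
\end{enumerate}
\end{theorem}

Thus even the \emph{logarithm} of the nonnegative rank is hard to estimate, with an exponential gap: $O((\log\log N)^5)$ against $\Omega(\log N)$. It follows that, under rETH, every efficiently computable lower bound on nonnegative rank is $N^{o(1)}$ on some matrices whose nonnegative rank is at least $N^{1/2-o(1)}$.

To state the consequence for factorization algorithms, say that an algorithm \emph{achieves} an increasing function $g$ if the following holds. On each nonnegative integer $N\times N$ matrix $M$, with probability at least $2/3$, it outputs a number $R\le g(\rkp(M))$ such that some matrix within Frobenius distance $N^{-8}$ of $M$ has a psd factorization of size $R$. An algorithm as in Question~\ref{q:1} achieves $g$. So does one that merely returns a number between $\rkp(M)$ and $g(\rkp(M))$, or between $\rks(M)$ and $g(\rks(M))$.

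\begin{theorem}\label{thm:approx}
No randomized polynomial-time algorithm achieves
\begin{enumerate}
\item $g(r)=2^{(\log r)^\kappa}$ for a constant $\kappa$, unless $3$-SAT has a randomized quasi-polynomial time algorithm;
\item $g(r)=2^{2^{(\log r)^{1/6}}}$, unless rETH fails.
\end{enumerate}
\end{theorem}

Both theorems come from a single unconditional reduction. Its main feature is that the rank in the satisfiable case does not depend on $N$, so we may choose $N$ as large as the hypothesis permits.

\begin{theorem}\label{thm:main}
There are a function $r=r(n)=2^{O(\log^5n)}$ and a randomized algorithm with the following behavior. Given a $3$-CNF formula of size $n$ and an integer $N$ with $r^6\le N\le 2^n$, it runs in time $N^{O(1)}$ and outputs an $N\times N$ matrix $M$ of ordinary rank at most $r$ with entries in $\{0,1,\dots,r\}$. With probability $1-o(1)$:
\begin{enumerate}
\item if the formula is satisfiable, then $\rkp(M)\le r$;
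\item if it is unsatisfiable, then every nonnegative $M'$ with $\norm{M-M'}_F\le N^{-8}$ has $\rkp(M')>N^{1/2}/r^2$ and $\rks(M')>N^{1/4}/r$.
\end{enumerate}
\end{theorem}

In outline, a row of $M$ holds random words of a linear code built from the formula. A column holds random vectors and some random \emph{masks}, and the row decides which masks are added to these vectors. The entry is essentially the number of coordinates in which the two sides disagree, minus one. A satisfying assignment gives a parity check of the code that most masks leave alone. This check certifies a disagreement, and the certificate is a small nonnegative factorization. If there is no satisfying assignment, the masks disturb every parity check. We then construct a \emph{pseudo-expectation}: a linear functional under which the two sides agree everywhere, and which is almost nonnegative on every small psd factorization. Finally we show that $N$ random rows and columns inherit the lower bound.

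Several ingredients have earlier sources. The code comes from the PCP-free hardness proof for minimum distance of Bhattiprolu, Guruswami and Ren \cite{BGR}, which builds on Austrin and Khot \cite{AK}. The masks are a tensor version of the noise in the short code \cite{short}, and Lemma~\ref{lem:count} is the derivative argument of Kaufman, Lovett and Porat \cite{KLP}. Matrices that count disagreements minus one were used by Hrube\v{s} \cite{Hru} and by G\"o\"os, Jain and Watson \cite{GJW}. Our sampling step adapts the counting arguments of \cite{Rot,BDP}. Lower bounds from pseudo-expectations go back to \cite{CLRS,LRS}. The closest recent works obtain exponential lower bounds for explicit problems from noise-smoothed functions \cite{KL} and from bounded independence \cite{BI}, and we claim no priority for these general principles. Our task is to make such a lower bound work for every unsatisfiable formula, while a single satisfying assignment collapses the rank.

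Section~\ref{sec:gadget} describes the reduction and Section~\ref{sec:complete} treats satisfiable formulas. Section~\ref{sec:pseudo} constructs the pseudo-expectation. Section~\ref{sec:sample} passes to the sample and proves the three theorems. Throughout, $n$ is sufficiently large.

\section{The Gadget and the Reduction}\label{sec:gadget}

We begin by fixing parameters. Let $m=n+1$, $\ell=8n$ and $c=\lceil\log(64\ell^2)\rceil$. Let $k$ be the least positive integer with
\begin{equation}\label{eq:k}
(3/2)^k>224\,\ell^2(2km+1)^{c+1}.
\end{equation}
Then $c<k=O(\log^2n)$. Put
\[
p=2k,\qquad \lambda=\Big\lfloor\frac{2^p}{4\ell}\Big\rfloor,\qquad b=\lceil p\log m\rceil+1,\qquad r=\ell^2m^p4^{pb+2}.
\]
Note that $\lambda\ge2^p/(8\ell)$ and $\log r=O(p^2\log m)=O(\log^5n)$.

Let $V=(\F^m)^{\otimes p}$, with the standard pairing $s\cdot z\in\F$. A \emph{product tensor} is a tensor $u_1\otimes\dots\otimes u_p$ with all $u_i\ne0$. A \emph{mask} is a random tensor $h=a_1\otimes\dots\otimes a_p$, where the $a_i\in\F^m$ are independent and uniform.

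\begin{definition}
The \emph{weight} of $s\in V$ is $\wt(s)=\Pr[s\cdot h=1]$, where $h$ is a mask.
\end{definition}

A product tensor has weight exactly $2^{-p}$. Also $\wt(s+s')\le\wt(s)+\wt(s')$, and $\wt(s)\le1/2$ because $s\cdot h$ is linear in $a_1$.

\subsection{A Code from a Formula}

\begin{lemma}\label{lem:code}
From a formula of size $n$ one can compute, in time $m^{O(p)}$, a subspace $D\subseteq V$ with the following properties. If the formula is satisfiable, then $D$ contains a product tensor. Otherwise every nonzero $s\in D$ has $\wt(s)\ge(3/8)^k$.
\end{lemma}

\begin{proof}
Take $m$ unknowns over $\F$: one called $u_0$, one for each variable and one for each clause. To a positive literal on variable $i$ associate the linear form $u_0+u_i$, and to a negative literal the form $u_i$. When $u_0=1$, the form equals $1$ exactly when the literal is false. For a clause with unknown $u_a$ and forms $f_1,f_2,f_3$, impose $u_0u_a=f_1f_2$ and $u_af_3=0$. Also impose $u_i^2=u_0u_i$ for all $i$. Every nonzero solution has $u_0=1$, so a nonzero solution exists exactly when the formula is satisfiable.

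Replace each monomial $u_iu_j$ by $X_{ij}$, and let $D_0$ be the space of symmetric $m\times m$ matrices that satisfy the resulting linear equations. A symmetric rank-one matrix over $\F$ has the form $u\otimes u$. Hence $D_0$ contains a rank-one matrix exactly when the formula is satisfiable. Let $D=D_0^{\otimes k}$. In the satisfiable case $D$ contains $u^{\otimes p}$.

In the unsatisfiable case each nonzero $X\in D_0$ satisfies
\[
\Pr[a_1^TXa_2=1]=\tfrac12\big(1-2^{-\operatorname{rank}X}\big)\ge\tfrac38 .
\]
Now use induction on $k$. Write a nonzero $s\in D$ as $\sum_iX_i\otimes s_i$, where the $X_i$ form a basis of $D_0$ and $s_i\in D_0^{\otimes(k-1)}$. Some $s_i$ is nonzero. So with probability at least $(3/8)^{k-1}$ the matrix $\sum_i\big(s_i\cdot(a_3\otimes\dots\otimes a_p)\big)X_i$ is a nonzero element of $D_0$, and the displayed bound applies to it.
\end{proof}

\subsection{Counting Light Tensors}

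We will need to know that few tensors have weight close to $2^{-p}$.

\begin{lemma}\label{lem:count}
At most $\exp\big(5(pm+1)^{c+1}\big)$ tensors $s\in V$ have $\wt(s)\le16\ell^22^{-p}$.
\end{lemma}

\begin{proof}
Let $v=pm$. The tensor $s$ is determined by the function $f(a_1,\dots,a_p)=s\cdot(a_1\otimes\dots\otimes a_p)$, a polynomial of degree at most $p$ on $\F^v$. For independent uniform $t_1,\dots,t_{p-c}\in\F^v$ consider the iterated derivative
\[
f_t(a)=\sum_{I\subseteq[p-c]}f\Big(a+\sum_{i\in I}t_i\Big).
\]
It has degree at most $c$. For fixed $a$, each term with $I\neq\emptyset$ evaluates $f$ at a uniform point. Therefore $\Pr_t[f_t(a)\ne f(a)]\le2^{p-c}\wt(s)\le1/4$.

By Hoeffding's inequality, the majority of $6v+1$ independent derivatives differs from $f$ at $a$ with probability at most $e^{-(6v+1)/8}<2^{-v}$. So for some choice of derivatives the majority equals $f$ everywhere. There are at most $2^{(v+1)^c}$ polynomials of degree at most $c$, and hence at most $2^{(6v+1)(v+1)^c}\le\exp(5(v+1)^{c+1})$ possibilities for $f$.
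\end{proof}

\subsection{The Reduction}

Let $C=D^\perp\subseteq V$. We first define a very large matrix $\calM$, whose rows and columns are indexed by finite probability spaces $\calX$ and $\calY$. Below, $j\in[\ell]$ indexes \emph{copies} and $\nu\in[\lambda\ell]$ indexes the masks of a copy. All random choices are independent.

\begin{description}
\item[Rows.] A row $x=(z,g)\in\calX$ consists of uniform words $z_j\in C$ and uniform bits $g_{j\nu}\in\F$.
\item[Columns.] A column $y=(w,h)\in\calY$ consists of uniform tensors $w_j\in V$ and masks $h_{j\nu}$.
\end{description}

\begin{definition}
For a row $x$ and a column $y$, the \emph{residual} of copy $j$ is
\[
\rho_j=z_j+w_j+\sum_\nu g_{j\nu}h_{j\nu}\in V .
\]
The \emph{hit set} of a product tensor $s$ is $H_j(s)=\{\nu: s\cdot h_{j\nu}=1\}$; it depends only on the column. Let $\phi_{j,s}(x,y)$ be the real number $1$ if $|H_j(s)|\le b$ and $s\cdot\rho_j=1$, and $0$ otherwise. Finally, with $s$ ranging over the $m^p$ standard basis tensors, set
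\[
\calM(x,y)=\sum_{j}\sum_{s}\phi_{j,s}(x,y)-1 .
\]
\end{definition}

By a \emph{rectangle} we mean the product of a $0/1$ function of $x$ and a $0/1$ function of $y$.

\begin{claim}\label{cl:rect}
Each $\phi_{j,s}$ is a sum of at most $2^{pb+1}$ rectangles. Consequently $\calM(x,y)=\langle\xi(x),\zeta(y)\rangle$ for some vectors $\xi(x),\zeta(y)\in\{-1,0,1\}^r$.
\end{claim}

\begin{proof}
We have $s\cdot\rho_j=s\cdot z_j+\sum_{\nu\in H_j(s)}g_{j\nu}+s\cdot w_j$. Once $H_j(s)$ and $s\cdot w_j$ are fixed, this depends only on the row. There are at most $(\lambda\ell+1)^b\le2^{pb}$ hit sets of size at most $b$, which gives the first statement. The second follows because $\ell m^p2^{pb+1}+1\le r$.
\end{proof}

The reduction draws rows $x_1,\dots,x_N$ and columns $y_1,\dots,y_N$ independently, and outputs the corresponding $N\times N$ submatrix $M$ of $\calM$. If some entry is negative, it outputs the zero matrix instead. This takes time $N^2r^{O(1)}=N^{O(1)}$. The output has rank at most $r$ and integer entries between $0$ and $\ell m^p\le r$.

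Negative entries are rare. For a fixed basis tensor $s$, the set $H_j(s)$ is empty with probability at least $1-\lambda\ell2^{-p}\ge3/4$. Since $w_j$ is uniform, $\phi_{j,s}=1$ with probability at least $3/8$, independently for each $j$. So a negative entry appears with probability at most $N^2(5/8)^\ell\le2^{-3n}$. We disregard this event from now on.

\section{Completeness}\label{sec:complete}

A satisfying assignment yields a factorization by tracing one violated parity check down to a violated coordinate.

\begin{lemma}\label{lem:complete}
If the formula is satisfiable, then $\rkp(M)\le r$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $s^*\in D$ be a product tensor. Build a binary tree of product tensors with root $s^*$ as follows. If a node $s$ has a factor with at least two nonzero coordinates, split the support of that factor into two nonempty parts. This gives children $s',s''$ with $s=s'+s''$. The leaves are distinct basis tensors, so the tree has fewer than $m^p$ internal nodes and fewer than $2m^p$ nodes in all.

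Call copy $j$ \emph{good} for a column if
\begin{enumerate}
\item $s^*\cdot w_j=1$,
\item $H_j(s^*)=\emptyset$, and
\item $|H_j(s)|\le b$ for every node $s$.
\end{enumerate}
The first condition has probability $1/2$ and is independent of the others. The second fails with probability at most $1/4$. The third fails with probability at most
\[
2m^p\binom{\lambda\ell}{b+1}2^{-p(b+1)}\le2m^p4^{-(b+1)}\le\tfrac14 .
\]
So each copy is good with probability at least $1/4$. Except with probability $N(3/4)^\ell\le2^{-2n}$, every sampled column has a good copy.

Fix $j$ and consider the columns whose first good copy is $j$. On these columns $\phi_{j,s^*}=1$ for every row, because $s^*\cdot z_j=0$. At an internal node, $\phi_{j,s}$ is the parity of $\phi_{j,s'}$ and $\phi_{j,s''}$. Over the reals this says
\[
\phi_{j,s'}+\phi_{j,s''}=\phi_{j,s}+2\phi_{j,s'}\phi_{j,s''}.
\]
Summing over the internal nodes gives
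\[
\sum_{s\text{ leaf}}\phi_{j,s}-1=2\sum_{s\text{ internal}}\phi_{j,s'}\phi_{j,s''}.
\]
Substitute this into the definition of $\calM$. A product of rectangles is a rectangle. So by Claim~\ref{cl:rect}, on these columns $\calM$ is a nonnegative combination of at most $\ell m^p2^{pb+1}+m^p4^{pb+1}\le r/\ell$ rectangles. Adding over the $\ell$ values of $j$ proves the lemma.
\end{proof}

\section{Soundness: A Pseudo-Expectation}\label{sec:pseudo}

In this section the formula is unsatisfiable. For a vector- or matrix-valued function $F$ on a probability space we write $\norm{F}=(\E|F|^2)^{1/2}$, where $|\cdot|$ is the Euclidean or Frobenius norm. Our goal is the following.

\begin{theorem}\label{thm:pseudo}
There is a linear functional $\pE$ on real functions on $\calX\times\calY$ such that:
\begin{enumerate}
\item $\pE[\calM]=-1$;
\item $\big|\pE[\langle\alpha(x),\beta(y)\rangle]\big|\le\norm{\alpha}\norm{\beta}$ for all vector-valued functions $\alpha$ on $\calX$ and $\beta$ on $\calY$;
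\item $\pE[\tr(A(x)B(y))]\ge-5Re^{-\ell}$ whenever $A(x),B(y)$ are symmetric $R\times R$ matrices with $0\preceq A(x),B(y)\preceq I$.
\end{enumerate}
\end{theorem}

\subsection{Smoothing}

We would like to pair each row with a column that makes all residuals zero. Such columns may be far from typical. We repair this by discarding high Fourier frequencies.

Split the indices $\nu\in[\lambda\ell]$ into $\ell$ \emph{rounds} of $\lambda$ indices each. Write $g^i$ and $h^i$ for the bits and masks of round $i$ in all copies, and put
\[
\Delta_i=\Big(\sum_{\nu\text{ in round }i}g_{j\nu}h_{j\nu}\Big)_{j\in[\ell]}\in V^\ell .
\]
For $0\le i\le\ell$ let $\Omega_i$ be the product probability space of tuples $(w,g^{\le i},h^{>i})$, with $w$ uniform in $V^\ell$. Thus $\Omega_0=\calY$, while $\calX$ is the subset of $\Omega_\ell$ on which $w\in C^\ell$, with the uniform measure. For a function $F$ on $\Omega_{i-1}$ define a function on $\Omega_i$ by
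\[
(T_iF)(w,g^{\le i},h^{>i})=\E_{h^i}\,F(w+\Delta_i,\,g^{<i},\,h^{\ge i}),
\]
and let $T=T_\ell\cdots T_1$.

Every function on $\Omega_i$ has a Fourier expansion $F=\sum_{s\in V^\ell}(-1)^{s\cdot w}\widehat F_s$ in the variable $w$. The coefficients $\widehat F_s$ are functions of the remaining variables.

\begin{definition}
The \emph{degree} of $s=(s_1,\dots,s_\ell)\in V^\ell$ is $\deg s=\lambda\sum_j\wt(s_j)$. The orthogonal projection $\Pi_\tau$ keeps the Fourier terms of degree at most $\tau$. A function $F$ \emph{has degree at most $\tau$} if $\Pi_\tau F=F$.
\end{definition}

Since weight is subadditive, the degree of a product is at most the sum of the degrees.

\begin{lemma}\label{lem:smooth}
Each $T_i$ commutes with the projections $\Pi_\tau$. Moreover $\norm{T_iF}\le\norm{F}$ and $\norm{T_iF-\Pi_\tau T_iF}\le e^{-\tau/2}\norm{F}$.
\end{lemma}

\begin{proof}
Fix $s$. Let $\sigma$ be the random vector of bits $s_j\cdot h_{j\nu}$, where $j\in[\ell]$ and $\nu$ is in round $i$. Then
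\[
\widehat{(T_iF)}_s=\E_{h^i}\big[(-1)^{g^i\cdot\sigma}\widehat F_s\big],
\]
which proves the first statement. The bits of $\sigma$ are independent, and each is $1$ with probability at most $1/2$. So every value $\pi$ has $\Pr[\sigma=\pi]\le\prod_j(1-\wt(s_j))^\lambda\le e^{-\deg s}$. The function $\widehat F_s$ does not depend on $g^i$. By Parseval's identity in $g^i$, followed by Cauchy--Schwarz,
\[
\E_{g^i}\big|\widehat{(T_iF)}_s\big|^2=\sum_\pi\big|\E_{h^i}[1_{\sigma=\pi}\widehat F_s]\big|^2\le\sum_\pi\Pr[\sigma=\pi]\,\E_{h^i}\big[1_{\sigma=\pi}|\widehat F_s|^2\big]\le e^{-\deg s}\,\E_{h^i}|\widehat F_s|^2 .
\]
Average over the other variables and sum over the relevant $s$.
\end{proof}

Put $\gamma=5\ell(pm+1)^{c+1}$ and $d=4\ell+2\gamma$. The next lemma contains the only use of unsatisfiability.

\begin{lemma}\label{lem:degree}
\begin{enumerate}
\item At most $e^\gamma$ elements of $V^\ell$ have degree at most $2\ell$.
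\item Suppose $F$ has degree at most $d$, and fix all variables other than $w$. Then $|F|^2$ has the same mean on every coset of $C^\ell$ as on $V^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\deg s\le2\ell$, then each $s_j$ has weight at most $2\ell/\lambda\le16\ell^22^{-p}$. So Lemma~\ref{lem:count} gives the first part.

By Lemma~\ref{lem:code} and \eqref{eq:k}, each nonzero element of $(C^\ell)^\perp=D^\ell$ has degree at least
\[
\lambda(3/8)^k\ge\frac{(3/2)^k}{8\ell}>28\ell(pm+1)^{c+1}\ge2d .
\]
Hence if $s\ne s'$ both have degree at most $d$, then $s+s'\notin(C^\ell)^\perp$. The characters of degree at most $d$ are therefore orthonormal on every coset of $C^\ell$.
\end{proof}

We can now define the functional:
\begin{equation}\label{eq:pE}
\pE[G]=\E_{x\sim\calX}\Big[\big(\Pi_dT\,G(x,\cdot)\big)(x)\Big].
\end{equation}

\begin{proof}[Proof of parts 1 and 2 of Theorem~\ref{thm:pseudo}]
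Fix $x=(z,g)$. The function $\phi_{j,s}(x,\cdot)$ depends on $w$ only through $s\cdot w_j$, so it has degree at most $\lambda2^{-p}\le d$. Thus $\Pi_d$ has no effect in \eqref{eq:pE}. The value of $T\phi_{j,s}(x,\cdot)$ at $x$ is an average over columns with $w=z+\sum_i\Delta_i$. All residuals vanish for these columns, so $\pE[\phi_{j,s}]=0$. Since $\pE[1]=1$, we get $\pE[\calM]=-1$.

Next, $\pE[\langle\alpha,\beta\rangle]=\E_{x\sim\calX}\langle\alpha(x),(\Pi_dT\beta)(x)\rangle$. By Lemma~\ref{lem:degree}, $\Pi_dT\beta$ has the same norm on $\calX$ as on $\Omega_\ell$. By Lemma~\ref{lem:smooth} this norm is at most $\norm{\beta}$. Cauchy--Schwarz gives part 2.
\end{proof}

\subsection{Positivity}

The averaging operator $T$ preserves positivity, but the projection $\Pi_d$ need not. A small error on $\Omega_\ell$ is no help by itself, because $\calX$ may be a tiny subset of $\Omega_\ell$. We therefore write $TB$ as a sum of averaged squares plus a very small remainder, and show that each square stays almost nonnegative on $\calX$.

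Fix $A$ as in part 3. For a matrix-valued function $F$ on $\Omega_i$ let
\[
L_i(F)=\E_{x\sim\calX}\tr\Big(A(x)\,\big(\Pi_dT_\ell\cdots T_{i+1}F\big)(x)\Big).
\]
The argument for part 2 shows that
\begin{equation}\label{eq:L}
|L_i(F)|\le\sqrt R\,\norm{F}.
\end{equation}

\begin{lemma}\label{lem:square}
Let $U=T_iF$, where $F$ takes symmetric $R\times R$ values with $0\preceq F\preceq I$. Then $L_i(U^2)\ge-3Re^{-\ell}$.
\end{lemma}

\begin{proof}
We truncate the two factors of $U^2$ at different degrees. Let $P=\Pi_{2\ell}U$ and $Q=\Pi_{2\ell+2\gamma}U$. Both take symmetric values. Since $\norm{F}\le\sqrt R$, Lemma~\ref{lem:smooth} gives
\[
\norm{Q-P}\le\norm{U-P}\le e^{-\ell}\sqrt R,\qquad\norm{U-Q}\le e^{-\ell-\gamma}\sqrt R .
\]
The operator norm of $U$ is at most $1$ everywhere, and hence so is that of each Fourier coefficient of $U$. By the first part of Lemma~\ref{lem:degree}, the operator norm of $P$ is at most $e^\gamma$ everywhere. The identity
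\[
U^2-QP=U(U-P)+(U-Q)P
\]
now shows that $\norm{U^2-QP}\le2e^{-\ell}\sqrt R$. By \eqref{eq:L}, $L_i(U^2)\ge L_i(QP)-2Re^{-\ell}$.

The product $QP$ has degree at most $d$, so $\Pi_d$ has no effect in $L_i(QP)$. Draw $x=(z,g)\sim\calX$ and independent masks $h^{>i}$, and put
\[
\omega=\Big(z+\sum_{i'>i}\Delta_{i'},\;g^{\le i},\;h^{>i}\Big)\in\Omega_i .
\]
Then
\[
L_i(QP)=\E\tr\big(A(x)P(\omega)^2\big)+\E\tr\big(A(x)(Q-P)(\omega)P(\omega)\big).
\]
The first term is nonnegative, because $A(x)$ and $P(\omega)^2$ are psd. Given $g$ and $h^{>i}$, the first coordinate of $\omega$ is uniform on a coset of $C^\ell$. So the second part of Lemma~\ref{lem:degree} gives $\E|P(\omega)|^2=\norm{P}^2$ and $\E|(Q-P)(\omega)|^2=\norm{Q-P}^2$. As $A(x)$ has operator norm at most $1$, the second term is at least $-\norm{Q-P}\norm{P}\ge-Re^{-\ell}$.
\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{thm:pseudo}]
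Set $B_0=B$, and for $i=1,\dots,\ell$ set
\[
U_i=T_iB_{i-1},\qquad B_i=4U_i(I-U_i).
\]
The map $t\mapsto4t(1-t)$ sends $[0,1]$ into itself, and $T_i$ is an averaging operator. By induction, $0\preceq U_i,B_i\preceq I$. We have $T_iB_{i-1}=U_i^2+\frac14B_i$, and hence $L_{i-1}(B_{i-1})=L_i(U_i^2)+\frac14L_i(B_i)$. Iterating,
\[
\pE[\tr(AB)]=L_0(B_0)=\sum_{i=1}^\ell4^{1-i}L_i(U_i^2)+4^{-\ell}L_\ell(B_\ell).
\]
By Lemma~\ref{lem:square} and \eqref{eq:L}, this is at least $-4Re^{-\ell}-4^{-\ell}R\ge-5Re^{-\ell}$.
\end{proof}

\section{Soundness: Passing to the Sample}\label{sec:sample}

Theorem~\ref{thm:pseudo} concerns the whole of $\calM$, which is far too large to write down. We now show that a small factorization of the sample has a short description, and would therefore extend to most rows and columns of $\calM$.

\subsection{Short Descriptions of Factorizations}

We treat both kinds of factorization together. In the nonnegative case let $R=\lfloor N^{1/2}/r^2\rfloor$, and let $\calS$ be the space of diagonal $R\times R$ matrices. In the psd case let $R=\lfloor N^{1/4}/r\rfloor$, and let $\calS$ be the space of symmetric $R\times R$ matrices. Identify $\R^r\oplus\calS$ isometrically with $\R^q$. Since $N\ge r^6$, in both cases $q\le2N^{1/2}/r^2$.

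\begin{definition}
A \emph{description} is a symmetric $q\times q$ matrix $K$ whose entries are multiples of $N^{-7}$ in $[-1,1]$. A row $x$ \emph{fits} $K$ if there is $A\in\calS$ with $0\preceq A\preceq I$ such that
\[
|(I-K)\alpha|\le2N^{-4},\qquad\text{where }\alpha=(\xi(x),-NA).
\]
A column $y$ \emph{fits} $K$ if there is $B\in\calS$ with $0\preceq B\preceq I$ such that
\[
|K\beta|\le2N^{-4},\qquad\text{where }\beta=(\zeta(y),NB).
\]
\end{definition}

Any vectors $\alpha,\beta$ of this form satisfy
\begin{equation}\label{eq:ab}
|\alpha|,|\beta|\le\sqrt{r+N^2R}\le N^2,\qquad\langle\alpha,\beta\rangle=\calM(x,y)-N^2\tr(AB).
\end{equation}

\begin{lemma}\label{lem:describe}
Suppose $\norm{M-M'}_F\le N^{-8}$ and $M'_{ij}=\tr(A_iB_j)$ for psd matrices $A_i,B_j\in\calS$. Then all sampled rows and columns fit a single description.
\end{lemma}

\begin{proof}
First we normalize. Let $\Sigma=\sum_jB_j$. Replace $B_j$ by $\Sigma^{-1/2}B_j\Sigma^{-1/2}$, with the inverse taken on the range of $\Sigma$, and replace $A_i$ by $N^{-2}\Sigma^{1/2}A_i\Sigma^{1/2}$. The new matrices are psd, lie in $\calS$, and satisfy $M'_{ij}=N^2\tr(A_iB_j)$ and $B_j\preceq I$. Also $\tr A_i=N^{-2}\sum_jM'_{ij}\le(r+1)/N\le1$, so $A_i\preceq I$.

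Let $\alpha_i=(\xi(x_i),-NA_i)$ and $\beta_j=(\zeta(y_j),NB_j)$. By \eqref{eq:ab}, $\langle\alpha_i,\beta_j\rangle=M_{ij}-M'_{ij}$. Let $\Gamma=\sum_i\alpha_i\alpha_i^T$, and let $K_0$ be the orthogonal projection onto the eigenspaces of $\Gamma$ with eigenvalue greater than $N^{-8}$. Then
\[
(I-K_0)\alpha_i\alpha_i^T(I-K_0)\preceq(I-K_0)\Gamma(I-K_0)\preceq N^{-8}I,
\]
so $|(I-K_0)\alpha_i|\le N^{-4}$. Moreover
\[
|K_0\beta_j|^2\le N^8\beta_j^T\Gamma\beta_j=N^8\sum_i(M_{ij}-M'_{ij})^2\le N^{-8}.
\]
Round the entries of $K_0$ to obtain a description $K$. The operator norm of $K-K_0$ is at most $qN^{-7}\le N^{-6}$. By \eqref{eq:ab}, rounding changes each of the two norms by at most $N^{-4}$.
\end{proof}

\begin{lemma}\label{lem:misfit}
Suppose the formula is unsatisfiable, and let $\delta=1/(16r^2)$. For every description $K$, either the rows or the columns that do not fit $K$ have measure greater than $\delta$.
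\end{lemma}

\begin{proof}
Suppose not. Let $\chi(x)$ and $\psi(y)$ be the indicators of the rows and columns that fit. We have
\[
\calM-\chi\psi\calM=\langle(1-\chi)\xi,\zeta\rangle+\langle\chi\xi,(1-\psi)\zeta\rangle .
\]
Since $|\xi|,|\zeta|\le\sqrt r$, parts 1 and 2 of Theorem~\ref{thm:pseudo} give
\[
\pE[\chi\psi\calM]\le-1+2r\sqrt\delta=-\tfrac12 .
\]

For each row that fits, choose $A(x)$ and $\alpha(x)$ as in the definition. For each column that fits, choose $B(y)$ and $\beta(y)$. Set all four functions to zero elsewhere. By \eqref{eq:ab} and the symmetry of $K$,
\[
\chi\psi\calM=N^2\tr(AB)+\langle(I-K)\alpha,\beta\rangle+\langle\alpha,K\beta\rangle .
\]
Parts 2 and 3 of Theorem~\ref{thm:pseudo} now give $\pE[\chi\psi\calM]\ge-5N^2Re^{-\ell}-4N^{-2}$. As $R\le N$ and $e^{-\ell}\le N^{-8}$, this exceeds $-1/2$, a contradiction.
\end{proof}

\subsection{Proofs of the Main Theorems}

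\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time and the form of the output were checked in Section~\ref{sec:gadget}. Part 1 is Lemma~\ref{lem:complete}.

Let the formula be unsatisfiable. By Lemma~\ref{lem:misfit}, the whole sample fits a fixed description with probability at most $e^{-\delta N}$. The number of descriptions is at most
\[
N^{8q^2}\le\exp\big(32N\ln N/r^4\big)\le e^{\delta N/2},
\]
where the last step uses $r^2\ge1024\ln N$. So, except with probability $e^{-\delta N/2}=o(1)$, the sample fits no description. By Lemma~\ref{lem:describe}, no matrix within distance $N^{-8}$ of $M$ then has a factorization with psd factors in $\calS$. Smaller factorizations can be padded with zeros, so they are excluded too. Applying this to both choices of $\calS$ proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Apply Theorem~\ref{thm:main} with $\log N=\lceil n^{1/(\kappa+2)}\rceil$. Then $\log n=O(\log\log N)$, so $r(n)\le2^{\kappa'(\log\log N)^5}$ for a suitable $\kappa'$. An algorithm distinguishing the two cases would decide satisfiability in randomized time $2^{O((\log N)^{\kappa+1})}=2^{o(n)}$.
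\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
In the first case we may assume that $\kappa$ is a positive integer, and we take $\log N=\lceil\log n\rceil^{5\kappa+1}$. Then $\log g(r(n))=O(\log^{5\kappa}n)$. In the second case we take $\log N=\lceil\sqrt n\rceil$. Then $\log g(r(n))=2^{O(\log^{5/6}n)}$.

In both cases $r(n)$ and $g(r(n))$ are $N^{o(1)}$, so $g(r(n))<N^{1/4}/r(n)$. Run the supposed algorithm on the matrix of Theorem~\ref{thm:main}, and accept if its output is at most $g(r(n))$. This decides satisfiability with probability $2/3-o(1)$ in time $N^{O(1)}$. That time is quasi-polynomial in the first case and $2^{O(\sqrt n)}$ in the second.
\end{proof}

\section*{Concluding Remarks}

Enlarging the inner-dimension cannot replace structural assumptions such as separability, at least when the factorization must be exact or highly accurate. Our results say nothing about constant relative error.

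Three quantitative questions remain. Can the reduction be made deterministic? Can $N^{1/2-o(1)}$ be raised to $N^{1-o(1)}$? The square root comes from the $q^2$ entries of a description, so a different argument seems necessary. And can $2^{O((\log\log N)^5)}$ be lowered to $(\log N)^{O(1)}$, which would make the gap exponential in $r$? For circuit size, gaps of that kind follow from pseudorandom functions \cite{RR}, and Hrube\v{s}'s simulation of circuits by nonnegative factorizations \cite{Hru2} suggests the same route for nonnegative rank. We do not know how to reach such a gap from the worst-case hardness of $3$-SAT.

\end{document}
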